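\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Co{{\rm Co}_0}
\def\Muk{\widetilde{H}}
\def\D{{\mathcal D}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\P{{\mathcal P}}
\def\O{{\mathcal O}}
\def\HH{{\rm HH}}
\def\Hom{{\rm Hom}}
\def\Aut{{\rm Aut}}
\def\rk{{\rm rk}\,}
\def\m{{\mathfrak m}}
\def\hot{\mathbin{\widehat\otimes}}
\def\pf{\noindent{\bf Proof:\ }}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The finite groups of symplectic autoequivalences\\ of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We classify the finite groups of symplectic autoequivalences of derived categories of complex projective K3 surfaces. They are the subgroups of the Conway group $\Co$ whose fixed-point sublattice in the Leech lattice has rank at least~$4$. No invariant stability condition is assumed. We also determine which finite groups of Hodge isometries, symplectic or not, lift to groups of autoequivalences.
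\end{abstract}

\section{Introduction}

Let $X$ be a complex projective {\it K3 surface\/} and $\D=D^b(X)$ its bounded derived category of coherent sheaves. An autoequivalence of $\D$ acts by a Hodge isometry on the {\it Mukai lattice\/} $\Muk=H^*(X,\Z)$. It is called {\it symplectic\/} if it is the identity on $H^{2,0}(X)$. Let $\Lambda$ be the {\it Leech lattice\/} and $\Co$ its isometry group. If a group $G$ acts on a lattice $L$, we write $L^G$ for the fixed-point sublattice and $L_G$ for its orthogonal complement.

H\"ohn and Mason~\cite{HM} found that $\Co$ has $290$ orbits on the sublattices $\Lambda^G$. They expected the $161$ orbits of rank at least $4$ to lead to a classification of the finite groups of symplectic autoequivalences. Our main result is that classification.

\begin{thm}\label{main}
Let $G$ be a finite group of symplectic autoequivalences of $D^b(X)$. There is an embedding $G\subseteq\Co$ such that $\rk\Lambda^G\ge4$ and $\Muk_G(-1)\cong\Lambda_G$ as $G$-lattices. Conversely, every subgroup $G\subseteq\Co$ with $\rk\Lambda^G\ge4$ arises in this way from some $X$.
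\end{thm}

We deduce it from a statement about all autoequivalences. Let $N\subset\Muk$ be the algebraic sublattice. It has signature $(2,\rho)$, where $\rho$ is the Picard number. A {\it root\/} is a vector of norm $-2$. Let $\P^+$ be the set of $\Omega\in N\otimes\C$ whose real and imaginary parts span a positive plane with the standard orientation. Let $\P_0^+$ be the subset of those $\Omega$ which are orthogonal to no root of $N$.

Call $\Gamma\subseteq\Aut(\D)$ {\it periodic\/} if its image modulo the even shifts is finite. Each $g\in\Gamma$ then satisfies a relation $g^n=[2l]$ with $n>0$, and we put $\tau(g)=2l/n$. Since the shifts are central, $\tau$ is a multiple of a transfer map and hence a homomorphism. It vanishes if $\Gamma$ is finite.

\begin{thm}\label{general}
Let $\Gamma\subseteq\Aut(\D)$ be periodic.
\begin{itemize}
\itemsep0em
\item[(a)] An element of $\Gamma$ which acts trivially on $\Muk$ is an even shift.
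\item[(b)] There is $\Omega\in\P_0^+$ with $(\Omega,gu)=e^{i\pi\tau(g)}(\Omega,u)$ for all $g\in\Gamma$ and $u\in N$.
\end{itemize}
\end{thm}

\begin{cor}\label{lifting}
The kernel of the action of $\Aut(\D)$ on $\Muk$ is torsion-free. A finite group of Hodge isometries of $\Muk$ lifts isomorphically to $\Aut(\D)$ if, and only if, it fixes a vector of $\P_0^+$. It lifts isomorphically to $\Aut(\D)/\langle[2]\rangle$ if, and only if, it preserves the line through such a vector.
\end{cor}

The model for Theorem~\ref{main} is the theorem of Mukai~\cite{Mukai}, which relates finite groups of symplectic automorphisms of $X$ to the Mathieu group $M_{23}$. Gaberdiel, Hohenegger and Volpato~\cite{GHV} found that for sigma models the role of $M_{23}$ is taken by $\Co$. Huybrechts~\cite{Huy} carried this over to derived categories. He proved Theorem~\ref{main} for groups which {\it fix a stability condition\/} in Bridgeland's distinguished component. In particular, the converse part of Theorem~\ref{main} and the ``if'' parts of Corollary~\ref{lifting} are not new. The parallel problem for manifolds of type $K3^{[n]}$ was completed by Fu, Wang and Zheng~\cite{FWZ}.

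A finite group of automorphisms fixes an ample class, which is found by averaging. Stability conditions cannot be averaged, and this is what makes Huybrechts' hypothesis hard to remove. Fan and Lai~\cite{FL} removed it for $\rho=1$, using the description of $\Aut(\D)$ by Bayer and Bridgeland~\cite{BB}. In that case there is no nontrivial symplectic autoequivalence of finite order. As Section~\ref{lattices} shows, the first examples need $\rho\ge8$. Analogous lifting questions for diffeomorphisms were studied in~\cite{BK,FaLo}.

\medskip

Our method is to deform $\D$ in a noncommutative direction in which only a chosen sublattice $L\subset N$ stays algebraic. For suitable $L$ the generic fibre is small enough to be understood completely. The idea of studying autoequivalences on the generic fibre of a formal deformation is due to Huybrechts, Macr\`\i\ and Stellari~\cite{HMS}, who used commutative deformations. We analyze the generic fibre by a version of Langton's semistable reduction~\cite{Langton}. When $L$ is negative definite, we average t-structures by forming their join. This imitates the lattice structure of spherical Artin groups, cf.~\cite{Bestvina,BT}.

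Section~\ref{basics} collects facts about Mukai lattices and stability conditions. The generic fibres are constructed in Section~\ref{construction} and applied in Section~\ref{action}, where Theorem~\ref{general} is proved. Section~\ref{lattices} contains the proof of Theorem~\ref{main} and some consequences.

\medskip

One limitation should be stated. Our results show that every finite group of autoequivalences is isomorphic, compatibly with the action on $\Muk$, to one which fixes a stability condition. We do not prove that the given group itself fixes one, as asked in~\cite{FL}.

\section{Mukai lattices and stability conditions}\label{basics}

We write $\Hom^i(E,F)=\Hom(E,F[i])$ and $v(E)\in N$ for the Mukai vector, so that $\chi(E,F)=-(v(E),v(F))$. Serre duality pairs $\Hom^i(E,F)$ with $\Hom^{2-i}(F,E)$ through the trace ${\rm Tr}:\Hom^2(E,E)\to H^2(X,\O_X)\cong\C$.

An object $S$ is {\it spherical\/} if $\Hom^i(S,S)$ is one-dimensional for $i=0$, $2$ and zero otherwise. Its twist functor is denoted by $T_S$~\cite{ST}. Spherical objects are rigid and descend to a countable field of definition, so there are countably many of them.

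The Hochschild cohomology and homology of $X$ vanish in odd degrees. We have $\dim\HH^2=22$, $\HH_{-2}=H^2(X,\O_X)$, and $\HH_i=0$ for $|i|>2$. A class $\xi\in\HH^2$ gives an element $\xi_E\in\Hom^2(E,E)$ for each $E$. The linear form $\xi\mapsto{\rm Tr}(\xi_E)$ is the Chern character of $E$~\cite{Cal}. Hence
$${\rm Tr}(\xi_E)=\langle\xi,v(E)\rangle$$
for a pairing which embeds $N\otimes\C$ into the dual of $\HH^2$.

We use the following known results.

\begin{thm}\label{known}
\begin{itemize}
\itemsep0em
\item[(a)] {\rm\cite{HMS}} Autoequivalences preserve the orientation of positive planes in $N\otimes\R$.
\item[(b)] {\rm\cite{Bri,Huy,FL}} Each $\Omega\in\P_0^+$ is the central charge of a stability condition $\sigma$ in the distinguished component. The stabilizer of $\sigma$ in $\Aut(\D)$ maps isomorphically onto the group of Hodge isometries fixing $\Omega$. The stabilizer of the orbit $\C\cdot\sigma$ maps onto the group of Hodge isometries preserving $\C\Omega$, with kernel $\langle[2]\rangle$.
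\item[(c)] {\rm\cite[Thm.~1.4]{BB}} If $\rho=1$, the autoequivalences acting trivially on $\Muk$ form the product of $\Z$ and a free group.
\item[(d)] {\rm\cite{HuyChow,Voisin,SYZ}} The classes of spherical objects span a subspace of $K_0(X)\otimes\Q$ which $v$ maps isomorphically onto $N\otimes\Q$.
\end{itemize}
\end{thm}

All stability conditions $\sigma=(Z,\P)$ below lie in the distinguished component. We write $\phi^+(E)$ and $\phi^-(E)$ for the largest and smallest phase of a Harder--Narasimhan factor of $E$. The {\it mass\/} $m(E)$ is the sum of $|Z|$ over these factors. It is subadditive in exact triangles~\cite{Ikeda}. Given a norm on $N\otimes\R$, the support property provides a constant $\kappa$ such that
\begin{equation}\label{support}
\|v(A)\|\le\kappa\,m(A)\quad\mbox{for all semistable }A.
\end{equation}
In particular, only finitely many masses lie below any bound.

Call $\sigma$ {\it generic\/} if, for nonzero $u$, $u'\in N$, the number $Z(u)$ is never real and $Z(u)/Z(u')$ is real only when $u$ and $u'$ are proportional. The central charges of generic stability conditions are dense in $\P^+$.

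For generic $\sigma$, the stable factors of a semistable object have classes of norm at least $-2$ on a single ray. Each root is the class of a stable spherical object~\cite[Thm.~6.8]{BM}. This object is unique up to even shift, because two such objects of equal phase have $\chi=2$. So a semistable object whose class has negative norm is a direct sum of copies of one stable spherical object.

\begin{lem}\label{strict}
Let $A$ be semistable of phase $\phi>\phi^+(B)$, and let $B\to E\to A\to B[1]$ be an exact triangle whose last map is nonzero. Then $m(E)<m(A)+m(B)$.
\end{lem}

\pf Take cohomology with respect to the heart $\P(\phi-1,\phi]$. The mass of an object is the sum of the masses of its cohomology objects. We have an exact sequence
$$0\to H^0B\to H^0E\to A\to H^1B\to H^1E\to0,$$
and $H^jE=H^jB$ for all other $j$.

Suppose that $A\to H^1B$ has an image $I\neq0$. Then $I$ and the kernel are semistable of the maximal phase $\phi$. Thus $m(H^1E)=m(H^1B)-m(I)$ and $m(H^0E)\le m(H^0B)+m(A)-m(I)$, which proves the claim.

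Otherwise $H^0E$ is a nonsplit extension of $A$ by $H^0B$. Its Harder--Narasimhan polygon lies inside that of $A\oplus H^0B$. If the polygons were equal, $H^0E$ would have a subobject in $\P(\phi)$ with central charge $Z(A)$. This subobject would meet $H^0B$ trivially and split the extension. So the inclusion of convex polygons is strict, and so is the inequality between their lengths. \qed

\section{Construction of the generic categories}\label{construction}

Fix a periodic group $\Gamma$. We choose a small dg enhancement ${\bf A}$ of $\D$ which is semi-free and on which every element of $\Gamma$ is induced by a strict automorphism. To find one, note that the elements of $\Gamma$ are Fourier--Mukai transforms, hence self-equivalences of any enhancement~\cite{Toen}. They define a homotopy coherent action of a free group, which can be made strict~\cite[Prop.~1.3.4.25]{Lurie}. Then apply a functorial semi-free resolution.

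\paragraph{Deformations and lifts.}
Let $(R,\m)$ be a complete local noetherian $\C$-algebra with residue field $\C$. A {\it deformation\/} of ${\bf A}$ over $R$ is a pair $(d_R,h)$. Here $d_R$ is an $R$-linear derivation of degree one of the graded category ${\bf A}\hot R$ which reduces to the given differential, and $h$ is a family of elements $h_E\in{\bf A}^2(E,E)\hot\m$. We require
$$d_R^2=[h,\,\cdot\,],\qquad d_Rh=0.$$
Equivalences of deformations are generated by automorphisms congruent to the identity modulo $\m$, and by the substitutions $(d_R+[b,\,\cdot\,],\ h+d_Rb+b^2)$ with $b_E\in{\bf A}^1(E,E)\hot\m$.

These are the Maurer--Cartan elements and gauge equivalences of the dg Lie algebra ${\rm Der}({\bf A})\oplus\prod_E{\bf A}(E,E)[1]$. As ${\bf A}$ is semi-free, its cohomology is $\HH^{*+1}$. Since $\HH^3=0$, there is a deformation over $\O=\C[[t_1,\dots,t_{22}]]$, with tangent space $\HH^2$, such that every deformation is equivalent to a pull-back of it.

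We represent objects of $\D$ by twisted complexes $(M,a_0)$. Thus $M$ is a finite formal sum of shifts of objects of ${\bf A}$, and $a_0$ is a strictly triangular endomorphism of degree one with $da_0+a_0^2=0$. A {\it lift\/} of $(M,a_0)$ is an element $a\in{\rm End}^1(M)\hot R$ which reduces to $a_0$ and whose curvature
$$\Theta(a)=h+d_Ra+a^2$$
vanishes. Lifts form a pretriangulated dg category over $R$, with differential $f\mapsto d_Rf+a'f-(-1)^{|f|}fa$ on morphisms from $a$ to $a'$. Equivalent deformations give isomorphic categories of lifts. We use three standard facts.

\begin{itemize}
\itemsep0em
\item[(L1)] A lift can be transported along a homotopy equivalence $M\to M'$ of twisted complexes. Indeed, the obstructions lie in the cohomology of the acyclic cone of ${\rm End}(M')\to\Hom(M,M')$. So we may speak of lifts of objects of $\D$.
\item[(L2)] The obstruction to extending a lift of $E$ by one order is the class of the curvature, with values in $\Hom^2(E,E)$. Lifts are unique up to isomorphism if $\Hom^1(E,E)=0$.
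\item[(L3)] By homological perturbation, the morphism complex between lifts of $E$ and $F$ is homotopy equivalent to $\Hom^*(E,F)\otimes R$, with a differential that vanishes modulo $\m$. This is compatible with base change.
\end{itemize}

\begin{lem}\label{potential}
A deformation over $R$ determines a homomorphism $W:K_0(X)\to\m$, up to a unit of $R$. It is compatible with base change and isomorphisms, and has the following properties.
\begin{itemize}
\itemsep0em
\item[(a)] If $E$ has a lift, then $W(E)=0$.
\item[(b)] A spherical object $E$ with $W(E)=0$ has a unique lift.
\item[(c)] For the deformation over $\C[t]/t^2$ with class $\xi$, we have $W(E)=t\langle\xi,v(E)\rangle$.
\end{itemize}
Moreover, lifts satisfy Serre duality of dimension two over $R$.
\end{lem}

\pf Let ${\bf A}_\natural$ be the quotient of $\bigoplus_E{\bf A}(E,E)$ by the graded commutators. Since ${\bf A}$ is semi-free, $H^j({\bf A}_\natural)$ is the cyclic homology group ${\rm HC}_{-j}$ for $j\ge1$~\cite{FT}. The values of $\HH_*$ therefore give
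$$H^1({\bf A}_\natural)=H^3({\bf A}_\natural)=0,\qquad H^2({\bf A}_\natural)=H^2(X,\O_X).$$
The natural map from $\Hom^2(E,E)$ to the last group is ${\rm Tr}$.

On ${\bf A}_\natural\hot R$ we have $d_R^2=0$. By homological perturbation, its second cohomology is free of rank one over $R$, compatibly with base change. Identify it with $R$. Composition followed by the supertrace then pairs the morphism complexes between two lifts. This pairing is perfect modulo $\m$, hence perfect.

For a twisted complex on $M$, let $W(M)$ be the class of the supertrace of $h$ on $M$. This is additive on cones. Let $a$ be any element reducing to $a_0$. The supertrace of $d_Ra$ is exact, and that of $a^2=\frac12[a,a]$ is zero. So $W(M)$ is also the class of the supertrace of $\Theta(a)$, which gives (a). Contractible twisted complexes lift by (L2). Hence $W$ is invariant under homotopy equivalence and descends to $K_0(X)$.

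For (b), suppose that $\Theta(a)\equiv0$ modulo $\m^k$. The obstruction in $\Hom^2(E,E)\otimes\m^k/\m^{k+1}$ has trace $W(E)=0$. It vanishes because ${\rm Tr}$ is injective for spherical $E$. Uniqueness is (L2).

For (c), the element $h_E/t$ is the component of length zero of a Hochschild cocycle for $\xi$, and so represents $\xi_E$. \qed

\paragraph{Generic ranks.}
Apply the lemma over $\O$. By Theorem~\ref{known}(d), the values of $W$ on spherical objects define a linear map $N\otimes\Q\to\O$. Its linear term is the pairing $\langle\ ,\ \rangle$.

Let $L\subset N$ be a primitive sublattice of rank less than $22$, and let $\O_L$ be the quotient of $\O$ by the ideal generated by the image of $L$. This is a power series ring whose tangent space is the annihilator of $L$. Every spherical object $E$ with $v(E)\in L$ has a unique lift $\widetilde E$ over $\O_L$. For two such objects we put
$$e_L^j(E,F)=\mbox{rank of }\Hom^j(\widetilde E,\widetilde F)\mbox{ over }\O_L.$$

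An {\it arc\/} is a local homomorphism $\O_L\to\C[[t]]$. By (L3), the ranks along an arc are at least the numbers $e_L^j$. Call the arc {\it generic\/} if equality holds for all pairs $E$, $F$, and if its tangent vector annihilates no element of $N\setminus L$. These conditions require countably many nonzero power series to remain nonzero. So a linear arc in a very general direction is generic.

\begin{prop}\label{ranks}
Let $E$ and $F$ be spherical objects with classes in $L$.
\begin{itemize}
\itemsep0em
\item[(a)] $\sum_j(-1)^je_L^j(E,F)=\chi(E,F)$.
\item[(b)] If $L\subseteq L'$, then $e_L^j(E,F)\le e_{L'}^j(E,F)$.
\item[(c)] If $g\in\Gamma$, then $e_{gL}^j(gE,gF)=e_L^j(E,F)$.
\end{itemize}
\end{prop}

\pf Parts (a) and (b) follow from (L3). For (c), take the deformation along a generic arc of $\O_L$ and transport it by an automorphism of ${\bf A}$ inducing $g$. The result is equivalent to the pull-back along some homomorphism $\O\to\C[[t]]$. For this deformation $W$ vanishes on $gL$, so the homomorphism is an arc of $\O_{gL}$. Hence $e_{gL}^j(gE,gF)\le e_L^j(E,F)$. The same argument for $g^{-1}$ gives equality. \qed

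\paragraph{The category $\D_L$.}
Choose a generic arc of $\O_L$. Let $\D_L$ be the category whose objects are the lifts over $\C[[t]]$, with the morphism spaces tensored with $\C((t))$. It is triangulated and satisfies Serre duality of dimension two. By Lemma~\ref{potential}(a) and (c), an object which lifts has its class in $L$.

\begin{prop}\label{reduction}
Fix a generic stability condition. Every lift of an object $E$ is isomorphic in $\D_L$ to an iterated extension of lifts of semistable objects $A_1$, \dots, $A_r$ such that
$$\phi^+(E)\ge\phi(A_1)>\dots>\phi(A_r)\ge\phi^-(E),\qquad\sum v(A_j)=v(E),\qquad\sum m(A_j)\le m(E).$$
\end{prop}

\pf We use induction on $m(E)$, and may assume that $E$ is neither zero nor semistable. Let $A\to E\to B$ be the triangle in which $A$ is the factor of largest phase. By (L1), the lift has the block form
$$a=\begin{pmatrix}a_A&b\\ c&a_B\end{pmatrix},$$
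where the component $c$ from $A$ to $B$ is divisible by $t$.

Suppose that $t^k$ divides $c$. Conjugation by ${\rm diag}(t^k,1)$ is an isomorphism in $\D_L$ onto the lift with blocks $t^kb$ and $t^{-k}c$. The reduction $E'$ of this lift sits in a triangle $B\to E'\to A\to B[1]$, whose last map is the reduction of $t^{-k}c$.

If that map is nonzero, then $m(E')<m(E)$ by Lemma~\ref{strict}. Since $v(E')=v(E)$ and the phases of $E'$ lie between $\phi^-(E)$ and $\phi^+(E)$, the induction hypothesis finishes the proof. If the map is zero, it is the differential of some $u$ of degree zero from $A$ to $B$. The gauge transformation $1+t^ku$ then makes $c$ divisible by $t^{k+1}$.

If the second case occurs for every $k$, the gauge transformations converge and give $c=0$. The lift is then an extension of a lift of $B$ by a lift of $A$. Now apply the induction hypothesis to $B$. \qed

\medskip

By (L3), there are no morphisms from a lift of a semistable object to a lift of one of smaller phase. A lift of a nonzero semistable object is nonzero in $\D_L$, since its endomorphisms of degree zero form a torsion-free module. So these lifts define a slicing of $\D_L$, and each half-open interval of phases of length one gives a bounded heart.

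By Proposition~\ref{reduction}, a lift which is zero in $\D_L$ has a reduction of class zero. Hence $v$ is well defined on $\D_L$, and $\chi=-(v,v)$ holds there. By (L2), a semistable object of $\D_L$ of negative norm is a sum of copies of $\widetilde S$ for a stable spherical object $S$.

\section{The action on the Mukai lattice}\label{action}

We prove Theorem~\ref{general} in three steps.

\begin{itemize}
\itemsep0em
\item[\bf Step 1:] Find a vector $\Omega\in\P^+$ with the required transformation law, using lattices $L$ of rank two.
\item[\bf Step 2:] Move $\Omega$ off the root hyperplanes, using a negative definite lattice $L$.
\item[\bf Step 3:] Show that an element of finite order which acts trivially on $\Muk$ is trivial.
\end{itemize}

The image of $\Gamma$ in $O(N)$ is finite, so it preserves a positive plane in $N\otimes\R$. Changing the sign of the form on the orthogonal complement gives a $\Gamma$-invariant norm with $|(u,u')|\le\|u\|\,\|u'\|$. We use this norm throughout.

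\paragraph{Step 1: The positive plane.}
Fix a generic $\sigma$, with constant $\kappa$ as in~(\ref{support}). Let $E$ be spherical of class $\delta$. Suppose there is a stable object $S$ of class $\delta$ such that $e^j_{\Z\delta}(S,E)$ is $1$ for $j=0$, $2$ and zero otherwise. Then $S$ is unique, and we call $\psi(E)=\phi(S)$ the {\it generic phase\/} of $E$. Note that $e^{i\pi\psi(E)}$ is the direction of $Z(\delta)$.

\begin{lem}\label{pair}
Let $E$, $E'$ be spherical objects with linearly independent classes $\delta$, $\delta'$. Let $L$ be the saturation of $\Z\delta+\Z\delta'$ in $N$, and let $I$ be the index of $\Z\delta+\Z\delta'$ in $L$. Put $\nu=|(\delta,\delta')|$ and $M=\max(\|\delta\|,\|\delta'\|)$. Assume that, for some $\mu$,
$$m(E),\ m(E')\le\mu M,\qquad\nu\ge\max(4,I^2),\qquad\nu^2>4\kappa\mu IM^2.$$
Then $E$ and $E'$ have generic phases, and $e_L^p(E,E')\neq0$ for exactly one $p$. This $p$ satisfies
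$$(-1)^p(\delta,\delta')<0,\qquad0<\psi(E')+p-\psi(E)<2.$$
\end{lem}

\pf After shifting $E'$ we may assume that $(\delta,\delta')=\nu$. Choose stable objects $S$, $S'$ of classes $\delta$, $\delta'$ whose phases differ by less than one. Let $\A$ be a heart of the slicing of $\D_L$ which contains $\widetilde S$ and $\widetilde S'$.

An element of $L$ has the form $\alpha=x\delta+y\delta'$ with $x$, $y\in\frac1I\Z$, and
$$(\alpha,\alpha)=-2x^2-2y^2+2\nu xy.$$
If $xy<0$, this is less than $-2$, because $\nu\ge I^2$. It follows that every semistable object in $\A$, and hence every object of $\A$, has a class with $x$, $y\ge0$. An object of $\A$ with $y=0$ is a sum of copies of $\widetilde S$, and one with $x=0$ is a sum of copies of $\widetilde S'$. The image of a morphism between $\widetilde S$ and $\widetilde S'$ has $x=y=0$. By Serre duality, $\Hom^*(\widetilde S,\widetilde S')$ is therefore concentrated in degree one, where it has dimension $\nu$.

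Let $H^a\in\A$ be the cohomology objects of $\widetilde E$. There is a spectral sequence
$$\bigoplus_a\Hom^r(H^a,H^{a+q})\Longrightarrow\Hom^{r+q}(\widetilde E,\widetilde E)$$
which is concentrated in $0\le r\le2$. So the terms with $r=1$ survive. In particular $\Hom^1(H^a,H^a)=0$, and each nonzero $H^a$ has a class $\alpha$ of negative norm.

Suppose that such an $\alpha$ has $x$, $y>0$, say with $x\ge y$. Then $2x^2\ge x^2+y^2>\nu xy$, whence $x>\nu/2I$. Therefore
$$\|\alpha\|M\ge(\alpha,\delta')=x\nu-2y\ge\frac{x\nu}2>\frac{\nu^2}{4I}>\kappa\mu M^2.$$
The case $y\ge x$ is symmetric. But $\|\alpha\|\le\kappa\,m(E)\le\kappa\mu M$ by~(\ref{support}) and Proposition~\ref{reduction}, a contradiction.

So each $H^a$ is a sum of copies of $\widetilde S$ or a sum of copies of $\widetilde S'$. Both types cannot occur, since the surviving terms would then have dimension at least $\nu>2$. If two of the $H^a$ were nonzero, a morphism from the highest to the lowest would give an endomorphism of $\widetilde E$ of negative degree. Comparing classes, we conclude that $\widetilde E\cong\widetilde S[2k]$ for some $k$. In the same way $\widetilde E'\cong\widetilde S'[2k']$.

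By Proposition~\ref{ranks}(a) and (b), the generic phases exist and equal $\phi(S)+2k$ and $\phi(S')+2k'$. The only nonzero rank occurs for $p=1+2k-2k'$. Then $\psi(E')+p-\psi(E)=1+\phi(S')-\phi(S)$, which lies between $0$ and $2$. \qed

\begin{prop}\label{plane}
There is $\Omega_0\in\P^+$ with $(\Omega_0,gu)=e^{i\pi\tau(g)}(\Omega_0,u)$ for all $g\in\Gamma$ and $u\in N$.
\end{prop}

\pf By Theorem~\ref{known}(a), $\Gamma$ acts on its invariant positive plane by rotations. An oriented orthonormal basis of the plane gives $\Omega_0\in\P^+$ such that $Z_0=(\Omega_0,\,\cdot\,)$ satisfies $Z_0(gu)=\zeta(g)Z_0(u)$ for a character $\zeta$. The kernel of $Z_0$ on $N\otimes\R$ is negative definite. Fix $g$ with $g^n=[2l]$. We must show that $\zeta(g)=e^{2\pi il/n}$.

Let $w'=(0,0,1)$. For a divisor class $\beta$ put $\Psi=(\otimes\,\O_X(\beta))\circ T_{\O_X}$ and $w=\Psi w'=-(1,\beta,\beta^2/2)$. These vectors $w$ span $N\otimes\Q$ and depend polynomially on $\beta$. So we can choose $\beta$ with $(g^aw,w')\ne0$ for $0\le a<n$. Let $H$ be very ample and put
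$$E=\Psi(\O_X(kH)),\qquad E'=\O_X(jH),\qquad\delta=v(E),\qquad\delta'=v(E').$$
As $k$, $j\to\infty$, the vectors $\delta/k^2$ and $\delta'/j^2$ tend to positive multiples of $w$ and $w'$. Hence there is $\epsilon>0$ with $|(g^a\delta,\delta')|\ge\epsilon\|\delta\|\,\|\delta'\|$ for all $a$ and all large $k$, $j$.

Let $\sigma$ be generic with $Z$ close to $Z_0$. Pull back the linear resolution of $\O(k)$ along a finite map $X\to{\bf P}^2$ defined by $H$. This resolves $\O_X(kH)$ by $O(k^2)$ copies of $\O_X$, $\O_X(-H)$ and $\O_X(-2H)$. By subadditivity of the mass, there is a constant $\mu$, independent of $k$ and $j$, such that
$$m(g^aE)\le\mu\|\delta\|,\qquad m(g^aE')\le\mu\|\delta'\|\qquad(0\le a\le n).$$

Next we bound the index $I_a$ of $\Z g^a\delta+\Z\delta'$ in its saturation. Write $g^a\delta=(r_a,c_a,s_a)$. For large $k$ we have $|r_a|>1$, and hence $c_a\neq0$. Since $\delta'$ has rank one, $I_a$ is the largest integer dividing the vector $g^a\delta-r_a\delta'$. Taking norms shows that $I_a$ divides $2(r_a^2-1)$. Choose $j$ divisible by all the numbers $2(r_a^2-1)$. Then $I_a$ divides both $j$ and $c_a-r_ajH$, so it divides $c_a$. Thus $I_a\le\gamma\|\delta\|$ for a constant $\gamma$ independent of $k$ and $j$.

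Take $k$ so large that $\epsilon^2\|\delta\|>4\kappa\mu\gamma$, and then take $j$ large and divisible as above. Lemma~\ref{pair} now applies to the pair $(g^aE,E')$ and to its image $(g^{a+1}E,gE')$, for $0\le a<n$. By Proposition~\ref{ranks}(c), both pairs give the same degree $p_a$. So the numbers
$$d_a=\psi(E')+p_a-\psi(g^aE),\qquad d_a'=\psi(gE')+p_a-\psi(g^{a+1}E)$$
lie in the interval $(0,2)$.

Now let $Z\to Z_0$, with $k$ and then $j$ sufficiently large at each stage. The parity of $p_a$ is fixed by $(-1)^{p_a}(g^aw,w')<0$. Both $e^{i\pi d_a}$ and $e^{i\pi d_a'}$ tend to the direction of
$$(-1)^{p_a}\,\frac{Z_0(w')}{Z_0(g^aw)}=(-1)^{p_a}\,\frac{Z_0(gw')}{Z_0(g^{a+1}w)}.$$
This is not a positive real number $c$, for otherwise $(-1)^{p_a}w'-c\,g^aw$ would be a vector of positive norm in the kernel of $Z_0$. It follows that $d_a'-d_a\to0$.

Since $\psi(g^nE)=\psi(E)+2l$, we have
$$\sum_{a=0}^{n-1}(d_a'-d_a)=n\bigl(\psi(gE')-\psi(E')\bigr)-2l.$$
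So $\psi(gE')-\psi(E')\to2l/n$. On the other hand, $e^{i\pi(\psi(gE')-\psi(E'))}$ tends to $Z_0(gw')/Z_0(w')=\zeta(g)$. \qed

\paragraph{Step 2: Roots.}
Let $L\subset N$ be primitive and negative definite, and suppose that its set $\Delta$ of roots is not empty. For a bounded heart $\B$ in $\D_L$, write $\D_\B^{\le a}$ and $\D_\B^{\ge a}$ for the parts of its t-structure. Call $\B$ {\it admissible\/} if it has finite length, its simple objects are lifts of spherical objects, and their classes form a base of the root system $\Delta$.

The heart $\A$ given by the phases in $(0,1]$ for a generic $\sigma$ is admissible. Indeed, it is the extension closure of the lifts $\widetilde S_\delta$ of the stable objects with $\delta\in\Delta$ and ${\rm Im}\,Z(\delta)>0$. So it has finite length, and its simple objects are among the $\widetilde S_\delta$. Each of these roots $\delta$ is a sum of classes of simple objects. Two distinct simple objects $S$, $S'$ have $(v(S),v(S'))=\dim\Hom^1(S,S')\ge0$. Their classes lie in an open half-space, so they form a base.

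Let $S$ be a simple object of an admissible heart $\B$. The simple objects of $T_S^{-1}\B$ are $S[1]$ and the universal extensions of the other simple objects by $S$. Hence $T_S^{-1}\B$ is the {\it tilt of $\B$ at $S$}, whose nonpositive part is
$$\{U\in\D_\B^{\le0}\mid\Hom(U,S)=0\}.$$
By (L3), the twist can be formed over $\C[[t]]$ and commutes with reduction. So the tilt is again admissible. Its base is obtained by reflection in $v(S)$.

\begin{lem}\label{join}
Let $V$ be an object of $\D_L$ which has a shift of the sum of the simple objects of $\A$ as a direct summand. Put
$${\mathcal V}=\{F\in\D_L\mid\Hom^j(V,F)=0\mbox{ for all }j\le0\}.$$
Then ${\mathcal V}=\D_\B^{\ge1}$ for an admissible heart $\B$.
\end{lem}

\pf For a suitable shift $\B$ of $\A$ and some $k\ge0$ we have
\begin{equation}\label{sandwich}
V\in\D_\B^{\le0},\qquad{\mathcal V}\subseteq\D_\B^{\ge1-k}.
\end{equation}
If $k=0$ we are done, since the first condition gives $\D_\B^{\ge1}\subseteq{\mathcal V}$. We show how to lower $k$ when $k\ge1$.

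Starting from $\B$, tilt repeatedly at simple objects $S$ of the current heart which lie in $\B$ and satisfy $\Hom(V,S)=0$. Every heart $\B'$ reached in this way satisfies
$$V\in\D_{\B'}^{\le0},\qquad\D_\B^{\le-1}\subseteq\D_{\B'}^{\le0}\subseteq\D_\B^{\le0}.$$
So each simple object of $\B'$ lies in $\B$ or in $\B[1]$. Each step lowers by one the number of roots which are positive both for $\B$ and for the current heart. The process therefore stops at some heart $\B'$.

Let $F\in{\mathcal V}$. Then $F[1-k]$ lies in $\D_\B^{\ge0}\subseteq\D_{\B'}^{\ge0}$. Suppose that its zeroth cohomology with respect to $\B'$ has a simple subobject $S$. Then $\Hom(V,S)$ injects into $\Hom^{1-k}(V,F)=0$. There is a nonzero morphism $S\to F[1-k]$, so $S$ does not lie in $\B[1]$. Hence $S\in\B$ and we could tilt again, a contradiction. Thus~(\ref{sandwich}) holds for $\B'$ and $k-1$. \qed

\begin{prop}\label{roots}
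Let $L\subset N$ be primitive, negative definite and $\Gamma$-stable. If $L$ contains a root, there is a nonzero $\Omega'\in L\otimes\C$ with $(\Omega',gu)=e^{i\pi\tau(g)}(\Omega',u)$ for all $g\in\Gamma$ and $u\in N$.
\end{prop}

\pf We may assume from the outset that $\Gamma$ contains the shift $[1]$, for which $\tau=1$. Let $S_1$, \dots, $S_r$ be spherical objects whose lifts are the simple objects of $\A$. For $s\in\R$, let $V_s$ be the sum of the lifts of the objects $gS_a$ with $s\le\tau(g)<s+1$. This sum is finite. Lemma~\ref{join} gives an admissible heart $\B_s$ such that
$$\D_{\B_s}^{\ge1}=\{F\mid\Hom(\widetilde{gS_a},F)=0\mbox{ for all $a$ and all $g$ with }\tau(g)\ge s\}.$$
These categories increase with $s$, and $\B_{s+1}=\B_s[1]$.

Let $E$ be spherical with class in $L$. We have $\widetilde E\in\D_{\B_s}^{\ge1}$ if, and only if, $e_L^0(gS_a,E)=0$ for all $a$ and all $g$ with $\tau(g)\ge s$. We have $\widetilde E\in\D_{\B_s}^{\le0}$ if, and only if, $e_L^0(E,F)=0$ for all spherical $F$ with $\widetilde F\in\D_{\B_s}^{\ge1}$, because the negative shifts of the simple objects are among these $\widetilde F$. By Proposition~\ref{ranks}(c), it follows that
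$$\widetilde E\in\B_s\quad\Longleftrightarrow\quad\widetilde{gE}\in\B_{s+\tau(g)}.$$
So $g$ maps the base of $\B_s$ into the positive roots of $\B_{s+\tau(g)}$. If $\varrho_s$ denotes the sum of the positive roots of $\B_s$, then $g\varrho_s=\varrho_{s+\tau(g)}$.

The function $s\mapsto\varrho_s$ is piecewise constant of period $2$. Put
$$\Omega'=\int_0^2e^{i\pi s}\varrho_s\,ds.$$
Then $g^{-1}\Omega'=e^{i\pi\tau(g)}\Omega'$, which is the required transformation law.

To see that $\Omega'\neq0$, take a simple object $S$ of $\B_0$, of class $\alpha$. For $0\le s\le1$ the heart $\B_s$ is a tilt of $\B_0$, so it contains $S$ or $S[1]$. By monotonicity, the first case changes to the second at a single value $s_0$. Thus $\alpha$ is a positive root of $\B_s$ for $s_0-1<s<s_0$ and a negative root for $s_0<s<s_0+1$. So $\sin\pi(s-s_0)\cdot(\varrho_s,\alpha)$ has a constant nonzero sign on these two intervals. Its integral is the imaginary part of $e^{-i\pi s_0}(\Omega',\alpha)$, which is therefore nonzero. \qed

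\paragraph{Step 3: The kernel.}
Here we use an algebraic family, and the finiteness of the order enters through an equivariant category.

\begin{prop}\label{kernel}
An autoequivalence $\Phi$ of finite order which acts trivially on $\Muk$ is the identity.
\end{prop}

\pf Let $\Phi^n=1$. Choose a smooth projective family ${\mathcal X}\to Y$ of K3 surfaces over a smooth affine curve, with fibre $X$ at $y_0$ and with geometric generic fibre of Picard number one. We shall freely replace $Y$ by a smooth curve which is quasi-finite over it and has a point above $y_0$.

If the action of an autoequivalence of one fibre remains a Hodge isometry under parallel transport, then its kernel extends over an \'etale neighbourhood, see~\cite[\S3]{HMS}, \cite[\S7]{AT} and~\cite{Rei}. So $\Phi$ extends to a $Y$-linear autoequivalence. Extensions are locally unique since $\HH^1=0$, so $\Phi^n\cong{\rm id}$ over $Y$. By Theorem~\ref{known}(c), there is an isomorphism $\varphi:{\rm id}\to\Phi$ on the generic fibre. We show that a multiple of it extends to an isomorphism over $Y$.

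The only obstruction to a coherent action of $\Z/n$ on the dg category of perfect complexes on ${\mathcal X}$ lies in $H^3(\Z/n,\O(Y)^\times)$~\cite{BP}. It vanishes after inflation to $\Z/n^2$. Let ${\mathcal C}$ be the equivariant category for the resulting action of $\Z/n^2$. It is smooth and proper over $Y$. Since $\Phi$ fixes the relative $2$-form, its Serre functor is $[2]$~\cite{BP}. Hence $\HH_2({\mathcal C}/Y)$ is a free module of rank one over the centre $\HH^0({\mathcal C}/Y)$.

The centre is the direct sum of the invariant parts of the modules $\Hom({\rm id},\Phi^a)$ for $0\le a<n^2$~\cite{Perry}. Rescale $\varphi$ so that $\varphi^{n^2}=1$. Then $\varphi$ lies in the centre of the generic fibre of ${\mathcal C}$. It is a linear combination, with constant coefficients, of idempotents. These split the generic fibre into $n^2$ copies of the derived category of the generic fibre of ${\mathcal X}$.

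The modules $\HH_j({\mathcal C}/Y)$ are vector bundles. The periodic cyclic homology ${\rm HP}_0({\mathcal C}/Y)$ is a vector bundle filtered by subbundles with quotients $\HH_{2j}({\mathcal C}/Y)$~\cite{Kaledin,Mathew}. We have $\HH_j({\mathcal C}/Y)=0$ for $j>2$, as this holds generically. So $\HH_2({\mathcal C}/Y)$ is the smallest of these subbundles. Moreover, ${\rm HP}_0({\mathcal C}/Y)$ carries the Gauss--Manin connection, which is natural in ${\mathcal C}$ and compatible with restriction to open subsets of $Y$~\cite{Getzler,PVV}.

By naturality, each of the idempotents acts on the generic fibre of ${\rm HP}_0$ as a horizontal endomorphism. In characteristic zero, a horizontal rational section of a vector bundle with connection has no poles. So the idempotents act on ${\rm HP}_0({\mathcal C}/Y)$. They preserve the subbundle $\HH_2({\mathcal C}/Y)$, since they do so generically. As this module is free of rank one over the centre, the idempotents belong to $\HH^0({\mathcal C}/Y)$, and so does $\varphi$.

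Thus $\varphi$ extends to a morphism ${\rm id}\to\Phi$ over $Y$. The relation $\varphi^{n^2}=1$ holds in $\HH^0({\mathcal X}/Y)=\O(Y)$, so $\varphi$ is an isomorphism. Now restrict to $y_0$. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{general}:} If $g\in\Gamma$ acts trivially on $\Muk$, then $\tau(g)$ is an even integer by Proposition~\ref{plane}. So $g\circ[-\tau(g)]$ has finite order, and it is the identity by Proposition~\ref{kernel}. This proves (a).

Let $U\subseteq N\otimes\C$ be the space of vectors with the transformation law in (b), and put $L=N\cap U^\perp$. By Proposition~\ref{plane}, $U$ meets $\P^+$. So $L$ is negative definite, and it is clearly primitive and $\Gamma$-stable. If $L$ contained a root, Proposition~\ref{roots} would give a nonzero vector in $U\cap(L\otimes\C)$. Such a vector is orthogonal to $L$, which is impossible as $L$ is nondegenerate. Hence no root is orthogonal to $U$, and a very general point of $U\cap\P^+$ lies in $\P_0^+$. \qed

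\medskip

Corollary~\ref{lifting} follows from Theorem~\ref{general} and Theorem~\ref{known}(b).

\section{The $161$ coinvariant lattices}\label{lattices}

\noindent{\bf Proof of Theorem~\ref{main}:} By Theorem~\ref{general}, $G$ acts faithfully on $\Muk$ and fixes a vector of $\P_0^+$. So $N_G$ is negative definite, contains no root, and has rank at most $\rho\le20$. Being symplectic, $G$ acts trivially on the transcendental lattice, whence $\Muk_G=N_G$.

Since $\Muk$ is unimodular of rank $24$, the group $G$ acts trivially on the discriminant group of $\Muk_G$, and that group needs at most $24-\rk\Muk_G$ generators. These are the hypotheses of the Leech embedding lemma of~\cite{GHV}, in the form proved in~\cite[Cor.~4.19]{MM} and~\cite{Zheng}. The lemma states that $\Muk_G(-1)$ embeds primitively into $\Lambda$, and that the action of $G$ extends by the identity on the orthogonal complement. This gives $G\subseteq\Co$ with $\Lambda_G\cong\Muk_G(-1)$ and $\rk\Lambda^G\ge4$.

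The converse is proved in~\cite[\S\S2--3]{Huy}. \qed

\medskip

The coinvariant lattices of finite symplectic groups are thus, up to sign, exactly those of entries $1$ to $161$ in~\cite[Table~1]{HM}. Table~\ref{summary} summarizes these entries. Its last row is the bound $\rho\ge\rk N_G=24-\rk\Lambda^G$.

\begin{table}[h]
\caption{Finite groups of symplectic autoequivalences, by rank of $\Lambda^G$.}\label{summary}
\smallskip
{\footnotesize
$$\begin{array}{l|*{10}{r}}
\rk\Lambda^G&24&16&12&10&9&8&7&6&5&4\\ \hline
\mbox{number of lattices}&1&1&3&4&4&10&9&32&34&63\\
\mbox{largest }|G|&1&2&4&8&16&512&48&1536&6144&245760\\
\rho\mbox{ at least}&1&8&12&14&15&16&17&18&19&20
\end{array}$$}
\end{table}

We close with some consequences.

\paragraph{Orders.}
If $\rho\le7$, then $D^b(X)$ has no nontrivial symplectic autoequivalence of finite order. In general, a finite symplectic group has order at most $245760$, and this is attained by $2^8{:}M_{20}$.

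An arbitrary finite group of autoequivalences has a normal symplectic subgroup with cyclic quotient. The quotient acts faithfully on the transcendental lattice and so has order at most $66$. Hence the orders of all finite groups of autoequivalences of complex projective K3 surfaces are bounded by $66\cdot245760$.

\paragraph{Single elements.}
A symplectic autoequivalence of finite order gives one of the $42$ conjugacy classes of $\Co$ with fixed-point lattice of rank at least $4$, listed in~\cite[Table~1]{HM2}. The possible orders are $1$, \dots, $12$, $14$ and $15$. These are the classes to which Duncan and Mack-Crane~\cite{DM} attach the Jacobi forms of Conway moonshine.

\paragraph{Isometries which do not lift.}
A nontrivial element of the Weyl group of a negative definite root sublattice of $N$ has a root in its coinvariant lattice. So every autoequivalence inducing it has infinite order. The same holds for an isometry which rotates a positive plane in $N\otimes\R$ nontrivially, although such an isometry may lift to an autoequivalence of finite order modulo shifts.

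\end{document}
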